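\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bl}{{\boldsymbol{\ell}}}
\newcommand{\cO}{\mathcal{O}}
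\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The $p$-converse theorem at odd Eisenstein primes]
{A short proof of the $p$-converse theorem\\ at odd Eisenstein primes}
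\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with a rational isogeny of odd prime degree $p$. For potentially good ordinary $p$, a theorem of Keller and Yin says that if the $p^\infty$-Selmer corank of $E$ is $0$ or $1$, then it equals the analytic rank. We give a shorter proof, which for curves without complex multiplication allows any reduction at $p$.

The key step is to deduce an Euler system divisibility from the norm relation for Heegner points and the normality of a power series ring. A congruence with elliptic units turns it into an equality. No Kolyvagin systems and no extensions of Heegner points along a tower ramified at $p$ are needed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main results}
Let $E/\Q$ be an elliptic curve. By the work of Gross--Zagier \cite{GZ} and Kolyvagin \cite{Kol}, if $L(E,s)$ vanishes to order $r\le1$ at $s=1$, then $E(\Q)$ has rank $r$ and $\Sha(E/\Q)$ is finite. In particular $\Sel_{p^\infty}(E/\Q)$ has corank $r$ for every $p$. Our aim is a new proof of the following converse, the main theorem of \cite{KY}.

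\begin{maintheorem}[Keller--Yin]\label{A}
Suppose that $E$ has potentially good ordinary reduction at the odd prime $p$ and that $E[p]$ is reducible. For $r\in\{0,1\}$,
\[
\corank_{\Z_p}\Sel_{p^\infty}(E/\Q)=r\ \Longrightarrow\ \ord_{s=1}L(E,s)=r .
\]
In that case $\rk_\Z E(\Q)=r$ and $\Sha(E/\Q)$ is finite.
\end{maintheorem}

A curve as in Theorem~\ref{A} never has complex multiplication (Lemma~\ref{noCM}). This is our only use of the hypothesis on the reduction, so we prove the following stronger statement.

\begin{maintheorem}\label{B}
The conclusions of Theorem~\ref{A} hold for every $E/\Q$ without complex multiplication and every odd $p$ such that $E[p]$ is reducible.
\end{maintheorem}

\subsection{Method of proof and outline of the paper}
As usual, one chooses an imaginary quadratic field $K$ over which the Selmer corank is one, and must show that the Heegner point $y_K$ has infinite order. We twist $T_pE$ by ring class characters ramified at a few inert primes $\ell$, and let these primes tend $p$-adically to $-1$. The limit is a family over $R=\Z_p[[t_1,\dots,t_k]]$. Its Selmer groups are the kernels of a square matrix $\bA$. Heegner points give vectors $\bz,\bz^*$ in the right and left kernels of $\bA$, and up to a nonzero constant
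\[
\bz\,\bz^*=u\cdot\adj(\bA),\qquad u=\cL^2/D .
\]
Here $\cL$ is a weighted sum of logarithms of Heegner points and $D$ is a minor of $\bA$. The proof has three steps.
\begin{enumerate}[I.]
\item We show that $u\in R[1/p]$. The formula above shows that $u$ is regular along any divisor where $\bA$ has corank one. If the corank along a divisor is larger, one more auxiliary prime makes it smaller along all nearby divisors of the enlarged family. Induction and normality finish the argument.
\item For a suitable family, $\cL^2$ and $D$ have the same valuation, less than $1$, at some character of finite order. This comes from the Eisenstein congruence and the class number formula for elliptic units. Hence $u$ is a unit.
\item At the trivial character, $\bA$ has corank at most one by hypothesis. So $\adj(\bA)$ does not vanish there, and neither does $\bz$.
\end{enumerate}
Section~\ref{local} contains the facts we need at $p$, Section~\ref{tame} constructs the families, and Section~\ref{eis} carries out the three steps.

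We use standard Galois cohomology, modular curves and complex multiplication, Serre's theorems on the image of Galois, and the results that reduce any $p$-converse theorem to a statement about $y_K$ (recalled in \S\ref{final}). The only further input is Theorem~\ref{BH}. It concerns characters of $K$, does not involve $E$, and takes the place that Rubin's main conjecture \cite{Rub} has in \cite{KY}.

\subsection{Relation to previous works}
Combining one divisibility with an Eisenstein congruence is the method of Greenberg--Vatsal \cite{GV}. It was carried to the anticyclotomic $\Z_p$-extension by Castella--Grossi--Lee--Skinner \cite{CGLS} and extended in \cite{KYa,KY}. The proof in \cite{KY} needs a $\Lambda$-adic Kolyvagin system with error terms, the regulator map and reciprocity law of \cite{JLZ} for an ordinary twist of $E$, the equivalence of two main conjectures, the Bertolini--Darmon--Prasanna and Katz $p$-adic $L$-functions, and Hida's theorem on $\mu$-invariants. None of these is used here.

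OpenAI has announced the $p$-converse for all $E$ and $p$ \cite{OA1}. For odd $p$ that argument rests on congruences between theta lifts and cusp forms on a unitary group of signature $(3,1)$. The notes of Burungale--Tian \cite{BT} simplify it in places and quote this automorphic part. We use no result of these papers, but we owe two ideas to \cite{OA1}: deforming along tame characters at moving primes, and obstructing first order lifts by a choice of Frobenius element. The sequel \cite{OA2} works with limits of finite free complexes, and adds tame variables both to control residual cohomology and to push jumps of Selmer groups into codimension two. We borrow these devices too. Ultrafilter limits of Kolyvagin primes were used earlier by Sweeting \cite{Swe}.

The local computation in Step~I goes back to Kolyvagin \cite{Kol}, and the pairing twisted by complex conjugation is used as in Howard \cite{How}. Lemma~\ref{values} is a form of the formula of \cite{BDP}; compare \cite{KrL} and \cite{BT}. Relating Heegner points to elliptic units at Eisenstein primes is an idea of Mazur \cite{Maz} and Gross \cite{Gr84}, developed through logarithms by Kriz \cite{Kri} and Kriz--Li \cite{KrL}. Our contribution is the induction in Step~I, and the observation that at an Eisenstein prime the whole proof then fits inside a family unramified at $p$.

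\subsection{Conventions}
Fix embeddings of $\ol\Q$ in $\C$ and $\ol\Q_p$, let $\tau$ be complex conjugation, and normalize $\ord_p(p)=1$. Lengths over a $p$-adic integer ring $\cO$ are scaled so that $\cO/p$ has length $1$. Frobenius elements are arithmetic, and we write $\chi(w)$ for $\chi(\Fr_w)$.

Let $N$ be the conductor of $E$, let $\sum a_mq^m$ be its newform, and let $\pi\colon X_0(N)\to E$ be a parametrization with $\pi(\infty)=0$. We scale the logarithm of $E$ so that $\log_E\pi(q)=\sum a_mq^m/m$. Put $P_\ell(X)=1-a_\ell X/\ell+X^2/\ell$, omitting the last term if $\ell\mid N$. Let $\rho$ be the Galois action on $T=T_pE$ and on $V=T\otimes\Q_p$. All Kummer maps are written $\kappa$.

\section{The reduction at $p$}\label{local}

\subsection{Complex multiplication}

\begin{lemma}\label{noCM}
If $E$ has complex multiplication and potentially good ordinary reduction at $p>2$, then $E[p]$ is irreducible.
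\end{lemma}
\begin{proof}
By Deuring's criterion $p$ splits in the CM field $k$, so $V$ is induced from a character $G_k\to\Z_p^\times$. Let $\theta$ be its reduction. The product $\theta\theta^\tau$ is the mod $p$ cyclotomic character of $G_k$, which is surjective and hence not a square. Thus $\theta\ne\theta^\tau$, and the induction of $\theta$ is irreducible.
\end{proof}

From now on $E$ and $p$ are as in Theorem~\ref{B}. Then $\rho$ has open image \cite{Se72}. Write $E[p]^{\rm ss}=\F_p(\phi)\oplus\F_p(\psi)$. We identify $\phi,\psi$ with their Teichm\"uller lifts, so $\phi\psi=\omega$ is the Teichm\"uller character.

\begin{lemma}\label{torsion}
The group $E(\Q_p^{\rm ur})[p^\infty]$ is finite. Equivalently, $T^{I_p}=0$.
\end{lemma}
\begin{proof}
Over $\Q_p^{\rm ur}$ the formal group has no torsion and the component group is finite. The identity component of the special fibre has no points of order $p$ unless the reduction is good ordinary. In that case a line of $V$ fixed by inertia would split the connected--\'etale sequence, which forces complex multiplication \cite[Ch.~IV, A.2.4]{Se68}.
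\end{proof}

\subsection{A local class}
Let $F$ run over the finite unramified extensions of $\Q_p$, let $E(F)^\wedge$ be the pro-$p$ completion of $E(F)$, and put
\[
\Log=P_p(\Fr)\circ\log_E\colon E(F)^\wedge\to F .
\]

\begin{lemma}\label{exp}
There are a power $\nu_0$ of $p$ and equivariant homomorphisms $\Exp\colon\cO_F\to E(F)^\wedge$, compatible as $F$ grows, such that $\nu_0\Log$ takes values in $\cO_F$, $\Log\circ\Exp=\nu_0$, and $\Exp(\Log y)=\nu_0y$ whenever $\Log y\in\cO_F$.
\end{lemma}
\begin{proof}
We claim that for some $j$ independent of $F$, the kernel of $\Log$ is killed by $p^j$ and its image lies between $p^j\cO_F$ and $p^{-j}\cO_F$. Granting this, let $\Exp x$ be $p^j$ times any preimage of $p^jx$, and let $\nu_0=p^{2j}$.

No root of $P_p$ is a root of unity, so the kernel is the torsion subgroup, which is bounded by Lemma~\ref{torsion}. For the image we may rescale $\log_E$ so that it maps the formal group $E_1(F)$ onto $p\cO_F$. If $p\mid N$, then $E(F)^\wedge/E_1(F)$ has bounded exponent, and one of $P_p(\Fr)$, $pP_p(\Fr)$ is an automorphism of $\cO_F$. This gives the claim. If $p\nmid N$, then $pP_p(\Fr)=\Fr^2-a_p\Fr+p$ kills the reduction of $E$, so $\Log$ takes values in $\cO_F$. The determinant of this operator on $\cO_F$ is $\pm[E(F):E_1(F)]$. Hence $\Log E_1(F)$ has index $[E(F)^\wedge:E_1(F)]$ in $\cO_F$, and the cokernel of $\Log$ has the same order as its kernel.
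\end{proof}

Choose trace-compatible generators $\alpha_F$ of normal integral bases of the $\cO_F$. By Shapiro's lemma the classes $\kappa(\Exp\alpha_F)$ define a class in $\rH^1(\Q_p,T\otimes\Z_p[[\Gal(\Q_p^{\rm ur}/\Q_p)]])$. Fix a cocycle $e$ representing it.

Let $\Lambda$ be a finite free $\Z_p$-algebra and $\Psi\colon\Gal(F/\Q_p)\to\Lambda^\times$ a character. Galois groups always act on $\Lambda$-modules through $\Psi$. We also write $e$ for the induced cocycle with values in $T\otimes\Lambda$. Its class over $F$ is $\kappa(\Exp\Omega)$, where
\[
\Omega=\sum_\sigma\sigma\alpha_F\otimes\Psi(\sigma).
\]
Since $F$ is unramified, $\Omega$ is a unit of $\cO_F\otimes\Lambda$ and a $\Lambda$-basis of its Galois invariants.

\begin{lemma}\label{eprim}
Let $B$ be a finitely generated $\Lambda$-module and $\beta\in B$. If $e\beta$ is zero in $\rH^1(\Q_p,T\otimes B)$, then $\nu_0^2\beta=0$.
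\end{lemma}
\begin{proof}
Send $y\in E(F)^\wedge$ to the coefficient of $\alpha_F$ in $\nu_0\Log y$. This functional extends to $\rH^1(F,T)$, because the cokernel of $\kappa$ is torsion-free. By local duality it is the cup product with some class. Its value is $\nu_0^2$ on $\Exp\alpha_F$ and $0$ on the other conjugates. Shapiro's lemma therefore gives a class for the inverse character whose cup product with $e$ is $\nu_0^2\in\Lambda$.
\end{proof}

\subsection{Logarithms of Heegner points}
Let $K$ be an imaginary quadratic field in which all primes dividing $2Np$ split, and let $h_K$ be its class number. Note that $\cO_K^\times=\{\pm1\}$. Let $v\mid p$ be the prime given by our embedding. Fix a power $M$ of $Np$ divisible by the conductors of $\phi$ and $\psi$, and an ideal $\fM$ with $\cO_K/\fM\cong\Z/M$ and $v\mid\fM$. Let $\Sigma$ be the set of primes dividing $\fM$. The rational prime below a prime $w$ is denoted $\ell$.

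The letter $n$ denotes a squarefree product of primes inert in $K$. Let $\cO_n$ be the order and $K[n]$ the ring class field of conductor $n$. For $A=\C/\cO_n$ put $x_n=(A,A[\fM^2])\in X_0(M^2)(K[n])$. Let $y_n=\pi(x_n)$ and $y_K=\Tr_{K[1]/K}y_1$. By \cite[Prop.~3.7]{Gr91},
\begin{equation}\label{norm}
\Tr_{K[n\ell]/K[n]}\,y_{n\ell}=a_\ell\, y_n .
\end{equation}

Let $Y/\Z_p$ be the affine curve classifying elliptic curves with an embedding of $\mu_{M^2}$. It is smooth with geometrically irreducible fibres, and remains so after adding the cusp $\infty$ \cite[\S9.3]{DI}. Let $\mathcal A$ be the $p$-adic completion of its coordinate ring. Irreducibility gives the $q$-expansion principle: after any finite extension of scalars, an element of $\mathcal A[1/p]$ is divisible by a power of the uniformizer if its $q$-expansion is. Since $A[v^\infty]$ is the formal group of the ordinary curve $A$, every conjugate of $x_n$ lifts to $Y(\ol\Z_p)$. We evaluate elements of $\mathcal A$ at such lifts.

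\begin{lemma}\label{values}
For $d\in\{p,M\}$ the series $\Phi_d=\sum_{(m,d)=1}a_mq^m/m$ belongs to $\mathcal A$, and for $\sigma\in\Gal(K[n]/K)$
\[
\Phi_d(\sigma x_n)=\log_E\Bigl(\prod_{w\in\Sigma,\ w\mid d}P_\ell(\Fr_w)\,\sigma y_n\Bigr).
\]
In particular $\Log(\sigma y_n)=\Phi_p(\sigma x_n)$ is integral.
\end{lemma}
\begin{proof}
Let $[\ell]$ be the substitution $q\mapsto q^\ell$. For a sufficiently divisible integer $c\neq0$, the combination $\pi_d=c\prod_{\ell\mid d}P_\ell([\ell])\,\pi$ is a morphism $X_0(M^2)\to E$, and $\log_E\pi_d(q)=c\Phi_d$. Enlarging $c$ and applying the formal exponential, we find that the formal parameter of $\pi_d(q)$ lies in $pq\Z_p[[q]]$. The extension of $\pi_d$ to a map from $Y\cup\{\infty\}$ to the N\'eron model therefore contracts the special fibre to the origin. So the parameter of $\pi_d$ lies in $p\mathcal A$, and $\log_E\circ\pi_d$ converges in $\mathcal A[1/p]$. The $q$-expansion principle gives $\Phi_d\in\mathcal A$. Finally, at a conjugate of $x_n$ the map $[\ell]$ divides the curve by its $w$-torsion, which is the action of $\Fr_w$.
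\end{proof}

\section{Tame Iwasawa theory}\label{tame}

\subsection{Selmer structures}\label{selmer}
Let $\Lambda$ be a local finite free $\Z_p$-algebra with residue field $\F_p$, and let $\Psi\colon\Gal(K[n]/K)\to\Lambda^\times$ have $p$-power order. Let $G_n$ be the Galois group of the maximal extension of $K$ unramified outside $nM$. In this subsection and the next, $B$ is a finitely generated $\Lambda$-module.

We use two Selmer complexes in the sense of \cite{Nek}. For a $\Z_p$-lattice $X$ with an action of $G_n$ and $W=X\otimes B$, the first is
\[
C^\flat(W)=\Cone\Bigl(C^\bullet(G_n,W)\to\bigoplus_{w\in\Sigma}C^\bullet(K_w,W)\Bigr)[-1].
\]
It imposes the zero condition at $\Sigma$ and no other condition. The second, $C(T\otimes B)$, imposes the zero condition at $v$, no condition at $\ol v$ or at the primes dividing $n$, and the unramified condition
\[
U_w=C^\bullet(G_{K_w}/I_w,\,T^{I_w}\otimes B)\to C^\bullet(K_w,T\otimes B)
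\]
at each $w\mid N$ with $w\nmid p$.

\begin{lemma}\label{square}
Each complex is represented, functorially in $B$, by a square matrix over $\Lambda$ acting as $B^m\to B^m$ in degrees $1,2$. For fixed $X$, the size $m$ is bounded in terms of the number of primes dividing $n$.
\end{lemma}
\begin{proof}
The complexes are exact functors of $B$ with bounded, finitely generated cohomology. Taking a minimal free resolution for $B=\Lambda$ reduces us to computing cohomology for $B=\F_p$. The zero condition at $v$ gives $\rH^0=0$. Since nothing is imposed at $\ol v$, the Poitou--Tate sequence gives $\rH^3=0$. The global Euler characteristic equals the local one at $v$, and all other terms contribute zero. So $\dim\rH^1=\dim\rH^2=m$. Each prime dividing $n$ increases $m$ by at most $\rk X$.
\end{proof}

For $B=\Lambda$ we denote the determinants by $D^\flat(X\otimes\Psi)$ and $D(\Psi)$. They generate the Fitting ideals of $\rH^2$, so they are well defined up to units and commute with base change.

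\begin{lemma}\label{imprimitive}
Let $\Lambda=\cO$ be a discrete valuation ring, and write $\chi$ for $\Psi$. Up to a unit, $D^\flat(T\otimes\chi)\equiv D^\flat(\phi\chi)D^\flat(\psi\chi)\pmod p$. Moreover
\[
\ord_pD^\flat(T\otimes\chi)=\ord_pD(\chi)+2\sum_{w\in\Sigma\setminus\{v\}}\ord_pP_\ell(\chi(w)^{-1}).
\]
\end{lemma}
\begin{proof}
The filtration of $E[p]$ represents $C^\flat(T\otimes\cO/p)$ by a block triangular matrix, which gives the congruence. For the formula, compare Euler characteristics. For $w\in\Sigma\setminus\{v\}$, the complexes differ at $w$ by $U_w$, and at $\ol w$ by the cone of $U_{\ol w}\to C^\bullet(K_{\ol w},T\otimes\cO)$. These contribute the valuations of
\begin{align*}
\det(1-\Fr_w\mid V^{I_w}\otimes\chi)&=1-a_\ell\ell\chi(w),\\
\det(1-\Fr_{\ol w}\mid\rH^1(I_{\ol w},V)\otimes\chi)&=1-a_\ell\ell^{-1}\chi(w)^{-1}.
\end{align*}
Since $a_\ell\in\{0,\pm1\}$, both have the valuation of $P_\ell(\chi(w)^{-1})$.
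\end{proof}

For a cocycle $c$ with values in $T\otimes B$ put $c^\tau(g)=\tau c(\tau g\tau)$, where $\tau$ acts on $T$ only. This is a cocycle for $\Psi^{-1}$. The Weil pairing $\langle\ ,\ \rangle$ gives local pairings
\[
[c,c']_w=\inv_w(c\cup c'^{\,\tau})=\pm[c',c]_{\ol w},
\]
with values in the tensor product of the two coefficient modules. They depend only on $c$ at $w$ and $c'$ at $\ol w$, and $\sum_w[c,c']_w=0$ for global classes. The same applies to the pairing $\F_p(\phi)\times\F_p(\psi)\to\mu_p$.

Now replace the zero condition at $v$ in $C(T\otimes B)$ by the map $B[-1]\to C^\bullet(K_v,T\otimes B)$, $\beta\mapsto e\beta$. Call the first cohomology group $\cS^+(B)$, and set
\[
\cS_T(B)=\{c\in\cS^+(B):[c,e]_{\ol v}=0\},\qquad
\cS_\theta(B)=\rH^1(C^\flat(\theta\otimes B))\quad(\theta=\phi,\psi).
\]
Let $X\in\{T,\phi,\psi\}$. An element of $\cS_X(B)$ has a representative whose component in $C^0(K_v,X\otimes B)$ is zero, and this determines its global component. So it has a canonical cocycle $G_n\to X\otimes B$, functorial in $B$, which we denote by the same letter.

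\begin{lemma}\label{matrix}
\begin{enumerate}[(i)]
\item There is a square matrix $\bA$ over $\Lambda$ such that $\cS_T(B)=\ker(\bA\mid B^{m+1})$ functorially, with $\beta$ as last coordinate. Its upper left $m\times m$ minor is $D(\Psi)$.
\item The kernel of $\cS_X(B)\to\rH^1(G_n,X\otimes B)$ is killed by a power of $p$ depending only on $E$ if $X=T$, and by $\prod_{w\in\Sigma}(\Psi(w)^{p-1}-1)$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The new condition at $v$ adds a column to the matrix of Lemma~\ref{square}. Thus $\cS^+(B)=\Hom(Q,B)$, where $Q$ is the quotient of $\Lambda^{m+1}$ by the $m$ rows. By Yoneda's lemma, $c\mapsto[c,e]_{\ol v}$ is evaluation at an element of $Q$. Take a lift of this element as the last row.

(ii) For $X=\theta$ the kernel is a quotient of $\bigoplus_{w\in\Sigma}\rH^0(K_w,\theta\otimes B)$. For $X=T$ we may assume $\beta=0$ by Lemma~\ref{eprim}. What remains is a subquotient of $\bigoplus_{w\mid M}(T\otimes B)^{I_w}/(T^{I_w}\otimes B)$, since $T^{I_v}=0$. Suitable elements $\sigma_1-1,\dots,\sigma_j-1$ with $\sigma_i\in I_w$ embed $T/T^{I_w}$ in $T^j$. This embedding has a left inverse up to a fixed power of $p$, and that power kills the summand at $w$.
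\end{proof}

\subsection{The Heegner vectors}
By Lemma~\ref{values}, we can define $\cL(\Psi)\in\Lambda$ by
\[
\sum_{\sigma\in\Gal(K[n]/K)}\Log(\sigma y_n)\otimes\Psi(\sigma)=\cL(\Psi)\,\Omega .
\]
Put $z=\cores_{K[n]/K}(\kappa(y_n)\otimes1)\in\rH^1(G_n,T\otimes\Lambda)$ and $N_n=\prod_{\ell\mid n}((\ell+1)^2-a_\ell^2)$.

\begin{proposition}\label{vectors}
There is an integer $\nu\ne0$, depending only on $E$ and $p$, with the following properties.
\begin{enumerate}[(i)]
\item There is a column $\bz$ with $\bA\bz=0$ and last entry $\nu\cL(\Psi)$, whose cohomology class is $\nu\nu_0z$.
\item There is a row $\bz^*$ with $\bz^*\bA=0$ and last entry $\nu N_n\cL(\Psi)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By Lemma~\ref{exp}, $\nu_0z=\cL(\Psi)e$ over the completion of $K[n]$ at $v$. Restriction to that field is injective by Lemma~\ref{torsion}, so the same holds over $K_v$. Next, $[z,e]_{\ol v}=0$, because over a finite extension both classes are combinations of Kummer classes and $\Lambda$ is torsion-free. At $w\mid N$ with $w\nmid p$, the obstruction to the unramified condition lies in $(\rH^1(I_w,T)\otimes\Lambda)^{\Fr_w=1}$. This group is torsion, since the only possible eigenvalue of $\Fr_w$ on $\rH^1(I_w,V)$ is $\pm\ell^{-1}$. Let $\nu$ kill the torsion of all these $\rH^1(I_w,T)$.

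(ii) Let $c\in\cS^+(B)$ and consider $\sum_w[c,\nu\nu_0N_nz]_w=0$. Unramified classes pair to zero. The term at $v$ is a multiple of $[e,z]_v=\pm[z,e]_{\ol v}=0$. At $\ell\mid n$ the residue fields of $K[n]$ are $\F_{\ell^2}$, so $z$ is locally killed by $\#E(\F_{\ell^2})$, which divides $N_n$. Only $\ol v$ remains, and we get $\nu N_n\cL(\Psi)[c,e]_{\ol v}=0$. For $B=Q$ and the universal class $c$, this says that $\nu N_n\cL(\Psi)$ times the last row of $\bA$ is a combination of the other rows.
\end{proof}

\subsection{Tame families}\label{families}
Fix a nonprincipal ultrafilter on $\mathbf N$. Limits over $i$ are taken along it, and ``for most $i$'' means on a set belonging to it. Let $\bG=G_K^{\mathbf N}\subset G_\Q^{\mathbf N}$, as abstract groups, and put $\rho(g)=\lim\rho(g_i)$. We extend $\phi$ and $\psi$ in the same way.

\begin{definition}
An \emph{auxiliary prime} is a sequence $\bl=(\ell_i)$ of primes inert in $K$ such that $\lim\ell_i=-1$ and $a_\bl:=\lim a_{\ell_i}\ne0$ in $\Z_p$. A \emph{family} $\bn$ is a finite set of auxiliary primes which are distinct at every index.
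\end{definition}

In a decomposition group at each $\ell_i$, choose a Frobenius element and a lift of a generator of tame inertia. This gives $g_\bl\in\tau\bG$ and $\sigma_\bl\in\bG$. The element $\sigma_{\bl,i}$ generates $\Gal(K[\ell_i]/K[1])\cong\F_{\ell_i^2}^\times/\F_{\ell_i}^\times$. Define $\eta_{\bl,i}\colon G_K\to\Z/(\ell_i+1)$ by requiring $g^{h_K}=\sigma_{\bl,i}^{\eta_{\bl,i}(g)}$ on $K[\ell_i]$. For a family $\bn$ put $n_i=\prod_{\bl\in\bn}\ell_i$ and
\begin{gather*}
R=\Z_p[[t_\bl:\bl\in\bn]],\qquad \Lambda_i=R/\bigl((1+t_\bl)^{\ell_i+1}-1:\bl\in\bn\bigr),\\
\Psi_i=\prod_{\bl\in\bn}(1+t_\bl)^{\eta_{\bl,i}}\colon\Gal(K[n_i]/K)\to\Lambda_i^\times .
\end{gather*}

Apply the preceding constructions to $(n_i,\Lambda_i,\Psi_i)$. The sizes of the matrices are constant for most $i$. Lift all entries to the compact ring $R$ and take limits. The kernels of $R\to\Lambda_i$ tend to zero, so the lifts do not matter and all identities persist. We obtain a character $\Psi\colon\bG\to R^\times$, the objects $\bA,\bz,\bz^*,D,\cL$, and square matrices for $\phi,\psi$ with determinants $D_\phi,D_\psi$. The integers $N_{n_i}$ tend to $N_\bn=\prod(-a_\bl^2)\neq0$.

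For any $R$-module $B$, let $\cS_X(B)$ be the kernel on $B$ of the corresponding limit matrix. This functor is left exact and commutes with localization. For finite $B$, it equals the group at index $i$ for most $i$, so its elements have cocycles $\bG\to X\otimes B$, $c(g)=\lim c_i(g_i)$. These extend functorially to finitely generated $B$ by inverse limits, and then to all $B$ by direct limits.

Lemma~\ref{matrix}(ii) remains true with $\bG$ in place of $G_n$. It suffices to see this for finite $B$. If $c$ is the coboundary of $x$, then so is $c_i$ for most $i$, since otherwise a sequence of counterexamples would be a counterexample in $\bG$.

Let $\bl\in\bn$, $g=g_\bl$ and $\sigma=\sigma_\bl$. Then $\rho(\sigma)=1$ and $\Psi(\sigma)=(1+t_\bl)^{h_K}$. Ring class fields are generalized dihedral over $\Q$, so $\tau$ inverts $\Psi$ and $\Psi(g^2)=1$. Since $\det\rho(g)=-1$, it follows that
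\begin{equation}\label{CH}
g^2-1=a_\bl\,\rho(g)\quad\text{on }T\otimes B .
\end{equation}
For every $c\in\cS_X(B)$ we also have
\begin{equation}\label{commute}
(g^2-1)\,c(\sigma)=(\Psi(\sigma)-1)\,c(g^2).
\end{equation}
Indeed, let $W=X\otimes B$ be finite, and map $G_K$ to $W\rtimes\operatorname{Aut}W$ using $c_i$. Inertia at $\ell_i$ maps to a $p$-group, and $g_i^2$ conjugates the image of $\sigma_i$ to its $\ell_i^2$-th power. As $\ell_i^2\to1$, the two images commute for most $i$. This is \eqref{commute}.

\subsection{A control theorem}
Let $\bn'=\bn\cup\{\bl\}$ be a family with one more member. We mark its objects with a prime, and write $t,g,\sigma$ for $t_\bl,g_\bl,\sigma_\bl$. Thus $R'=R[[t]]$, and $R$-modules are $R'$-modules killed by $t$.

\begin{proposition}\label{control}
Let $B$ be an $R$-module.
\begin{enumerate}[(i)]
\item $\cS_X(B)=\{c\in\cS'_X(B):c(\sigma)=0\}$.
\item If $B$ has no $p$-torsion, then $\cS_T'(B)=\cS_T(B)$.
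\item $\cL'|_{t=0}=a_\bl\cL$, and $D'|_{t=0}=a_\bl^2D$ up to a unit.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), a cocycle on $G_{n_i\ell_i}$ with values in a $G_{n_i}$-module factors through $G_{n_i}$ exactly when it vanishes at $\sigma_i$. Part (ii) follows from (i), \eqref{CH} and \eqref{commute}. The formula for $\cL'$ is \eqref{norm}. By the localization triangle, allowing ramification at $\ell_i$ multiplies $D(\Psi_i)$ by the Euler factor $\det(1-\ell_i^{-2}\rho(g_i)^2)$, which tends to $-a_\bl^2$.
\end{proof}

\begin{lemma}[Reciprocity]\label{recip}
Let $B$ be a quotient ring of $R$.
\begin{enumerate}[(i)]
\item Put $\mu=\prod_{\bl_0\in\bn}a_{\bl_0}$. If $c\in\cS'_T(B)$ and $b\in\cS_T(B)$, then
\[\mu\,\langle c(\sigma),\rho(g)b(g^2)\rangle=0.\]
\item Put $\mu=\prod_{\bl_0\in\bn}(\Psi(\sigma_{\bl_0})-1)$. If $pB=0$, $c\in\cS'_\phi(B)$ and $b\in\cS_\psi(B)$, then $\mu\,c(\sigma)\,b(g^2)=0$.
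\end{enumerate}
\end{lemma}
\begin{proof}
We may take $B$ finite and use $\sum_w[c,\mu b]_w=0$ at most indices $i$. The terms with $w\mid M$ vanish by the local conditions. Let $\bl_0\in\bn$. By \eqref{commute}, $(\Psi(\sigma_{\bl_0})-1)b$ is locally at $\bl_0$ the coboundary of $b(\sigma_{\bl_0})$. In case (i), \eqref{CH} and \eqref{commute} show that $a_{\bl_0}b$ is locally the coboundary of $\rho(g_{\bl_0})^{-1}b(g_{\bl_0}^2)$. So only the term at $\ell_i$ remains. There the coefficients and $b$ are unramified, and the tame pairing is a unit times $\mu\langle c(\sigma),b^\tau(g^2)\rangle$. Conjugating by $g$ instead of $\tau$ changes the class of $b^\tau$ by a unit, and gives a cocycle whose value at $g^2$ is $g\,b(g^2)$.
\end{proof}

\subsection{Choosing auxiliary primes}
Let $\bG_0=\ker\rho\cap\ker\Psi\subset\bG$.

\begin{lemma}\label{span}
Let $k$ be the residue field of a prime of $R$. Suppose that $X\otimes k$ is absolutely irreducible and that $\Psi(\sigma_\bl)\ne1$ in $k$ for some $\bl\in\bn$. Let $b_1,\dots,b_j$ be cocycles that are independent in $\rH^1(\bG,X\otimes k)$. Then the image of the homomorphism
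\[
\bG_0\to(X\otimes k)^j,\qquad h\mapsto\bigl(b_1((\tau h)^2),\dots,b_j((\tau h)^2)\bigr)
\]
spans the target over $k$.
\end{lemma}
\begin{proof}
Write $b=(b_1,\dots,b_j)$, $\sigma=\sigma_\bl$ and $\zeta=\Psi(\sigma)$. As $\zeta+1$ is a unit of $R$, we have $\zeta\ne\zeta^{-1}$ in $k$. The element $\sigma$ is central in $\bG/\bG_0$ and acts by $\zeta$, so $\rH^1(\bG/\bG_0,X\otimes k)=0$. Hence the $b_i$ remain independent on $\bG_0$. The span of $b(\bG_0)$ is $\bG$-stable, so by absolute irreducibility it is everything. Now $b((\tau h)^2)=b(\tau h\tau)+b(h)$, and replacing $h$ by $\sigma h\sigma^{-1}$ turns this into $\zeta^{-1}b(\tau h\tau)+\zeta b(h)$. The span of these two vectors contains $b(h)$.
\end{proof}

\begin{lemma}\label{cheb}
Let $h\in\bG_0$. There are families $\bn\cup\{\bl_m\}$, $m\geq1$, such that $g_m=g_{\bl_m}$ satisfies
\[
\rho(g_m)\to\rho(\tau),\qquad a_{\bl_m}\to0,\qquad b(g_m^2)\to b((\tau h)^2)\qquad(m\to\infty).
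\]
Here $b$ is any element of $\cS_X(B)$ with $B$ finitely generated, or any continuous cocycle $G_1\to\Z_p(1)$.
\end{lemma}
\begin{proof}
Choose a basis of $T$ in which $\rho(\tau)=\operatorname{diag}(1,-1)$. By the open image theorem there is $\gamma\in G_K$ with $\rho(\gamma)=\operatorname{diag}(x,x^{-1})$, where $1\neq x\in1+p\Z_p$. Put $g_m=\tau h\gamma^{m!}$. Then $\rho(g_m)$ has determinant $-1$ and trace $x^{m!}-x^{-m!}\ne0$. The three limits hold, because $\gamma^{m!}$ and its conjugates are eventually trivial in each finite quotient of $\bG$.

By Chebotarev's theorem, choose a prime not dividing $n_iM$ with a Frobenius element that agrees with $g_{m,i}$ on all extensions of $K$ of degree at most $i$ unramified outside $n_iM$. There are finitely many such extensions. These primes form $\bl_m$, and replacing $g_m$ by $g_{\bl_m}$ changes neither $\rho(g_m)$ nor any $b(g_m^2)$.
\end{proof}

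\section{Tame Iwasawa theory at Eisenstein primes}\label{eis}

\subsection{One divisibility}
In this subsection $\bn$ has at least two members and $D\cL\ne0$. By Proposition~\ref{control}(iii), the same then holds for all larger families. Put $u=\cL^2/D$.

Over the fraction field of $R$, the matrix $\bA$ has corank one, and its two kernels are spanned by $\bz$ and $\bz^*$. So $\adj(\bA)$ is proportional to $\bz\bz^*$. Comparing lower right entries gives
\begin{equation}\label{adj}
\bz\,\bz^*=\nu^2N_\bn\cdot u\cdot\adj(\bA).
\end{equation}
For a height one prime $\fP\ne(p)$ of $R$ with residue field $k$, put $d(\fP)=\dim_k\cS_T(k)\geq1$.

\begin{lemma}\label{obstruct}
Suppose $d(\fP)\ge2$ and $0\ne b_1\in\cS_T(k)$. Then there is a family $\bn'=\bn\cup\{\bl\}$ such that $b_1$ does not lift to $\cS'_T(k[t]/t^2)$.
\end{lemma}
\begin{proof}
Choose $b_2\in\cS_T(k)$ independent of $b_1$, and scale both into $\cS_T(B)$, where $B=R/\fP$. Their cohomology classes are independent by Lemma~\ref{matrix}(ii). The elements $\Psi(\sigma_{\bl_0})-1$, $\bl_0\in\bn$, are pairwise coprime, so they do not all lie in $\fP$, and Lemma~\ref{span} applies. By polarization, a nonzero quadratic form cannot vanish on an additive subgroup that spans the space. So for some $h\in\bG_0$,
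\[
\delta:=\bigl\langle b_1((\tau h)^2),\,b_2((\tau h)^2)\bigr\rangle\ne0 .
\]

Take $\bl=\bl_m$ as in Lemma~\ref{cheb}, and suppose that $b_1$ lifts. Then for some $0\neq\lambda\in B$ the element $\lambda b_1$ lifts to $\cS_T'(B[t]/t^2)$. Write the cocycle of the lift as $\lambda b_1+tc$. Since $b_1(\sigma)=0$, equations \eqref{CH} and \eqref{commute} give
\[
a_{\bl_m}\,\rho(g_m)\,c(\sigma)=h_K\lambda\, b_1(g_m^2).
\]
The lift vanishes modulo $(\lambda,t)$. By left exactness, $c\bmod\lambda$ is therefore the cocycle of an element of $\cS'_T(B/\lambda)$. Lemma~\ref{recip}(i) gives
\[
\mu\,\langle c(\sigma),\rho(g_m)b_2(g_m^2)\rangle\in\lambda B .
\]
Multiply by $a_{\bl_m}$, substitute, and cancel $\lambda$ in the domain $B$:
\[
\mu h_K\,\bigl\langle\rho(g_m)^{-1}b_1(g_m^2),\ \rho(g_m)b_2(g_m^2)\bigr\rangle\in a_{\bl_m}B .
\]
As $m\to\infty$, the left side tends to $-\mu h_K\delta\ne0$, while $a_{\bl_m}\to0$. So $b_1$ does not lift when $m$ is large.
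\end{proof}

\begin{theorem}\label{div}
We have $u\in R[1/p]$.
\end{theorem}
\begin{proof}
As $R$ is normal, it suffices to show that $u\in R_\fP$ for every height one prime $\fP\ne(p)$. We use induction on $d=d(\fP)$, for all families at once. If $d=1$, some entry of $\adj(\bA)$ is a unit at $\fP$, and \eqref{adj} gives the result.

Let $d\ge2$. The kernel $\cS_T(R_\fP)$ is a nonzero saturated submodule of a free module. So it contains an element $b$ with nonzero image $b_1\in\cS_T(k)$. Choose $\bn'$ as in Lemma~\ref{obstruct}, and let $\mathcal R$ be the localization of $R'$ at $(\fP,t)$. By Proposition~\ref{control}(ii), $\bA'$ has corank $d$ over the residue field $k$ of $\mathcal R$. After row and column operations over $\mathcal R$, we may discard an identity block and replace $\bA'$ by a $d\times d$ matrix $\bA_0$ with entries in the maximal ideal.

View $b$ as a vector in $R_\fP^d\subset\mathcal R^d$. Then $\bA_0b=ty$ for some $y\in\mathcal R^d$. Some entry of $y$ is a unit, for otherwise $b$ would lift $b_1$ to $k[t]/t^2$. Hence $t$ lies in the ideal generated by the entries of $\bA_0$. The only height one prime of $\mathcal R$ that could contain all these entries is therefore $(t)$. It does not, because $D'|_{t=0}\ne0$ shows that the corank there is at most one.

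Thus $d(\fP')<d$ for every height one prime $\fP'$ of $\mathcal R$. By induction and normality, $u'\in\mathcal R$. Setting $t=0$ and using Proposition~\ref{control}(iii), we get $u\in R_\fP$.
\end{proof}

\subsection{Comparing the two sides modulo $p$}
Let $\cO$ be the ring of integers of a finite extension of $\Q_p$. If $H$ is a finitely generated $\cO$-module of rank one and $x\in H$, put $\ind(x,H)=\len(H/\cO x)$. Extend this to $H\otimes_\cO\ol\Q_p$ by the rule $\ind(\lambda x,H)=\ord_p\lambda+\ind(x,H)$.

Let $\xi\colon G_n\to\cO^\times$ be a character of finite order that is nontrivial on the decomposition group of every prime dividing $nM$, and put $W=\cO(1)\otimes\xi$. Let $L^{(nM)}(\xi,s)$ be its $L$-function with those primes omitted. By Dirichlet's unit theorem,
\[
U_\xi=\bigl(\ol\Z[1/nM]^\times\otimes\ol\Q(\xi)\bigr)^{G_K}
\]
is a line over $\ol\Q$ on which the linear extension of $\log|\cdot|$ is injective. Restriction and Kummer theory identify $\rH^1(G_n,W)\otimes\ol\Q_p$ with $U_\xi\otimes\ol\Q_p$.

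\begin{theorem}[Stark; Bullach--Hofer]\label{BH}
There is $\eps_\xi\in U_\xi$ such that $\log|\eps_\xi|$ is the derivative of $L^{(nM)}(\xi,s)$ at $s=0$, and
\[
\ind\bigl(\eps_\xi,\rH^1(G_n,W)\bigr)=\len\rH^2(G_n,W).
\]
\end{theorem}

The element $\eps_\xi$ is the $\xi$-part of an elliptic unit \cite{Sta}. The formula is the $\xi$-part of the $p$-primary equivariant Tamagawa number conjecture at $s=0$ for abelian extensions $F/K$. For $p$ split in $K$, that conjecture is \cite[Thm.~6.9(a)]{BH}, which builds on \cite{Rub} and \cite{Ble}. It says that the Stark element is the image of a $\Z_p[\Gal(F/K)]$-basis of $\det^{-1}\mathrm R\Gamma(\cO_F[1/nM],\Z_p(1))$; see \cite[Thm.~5.14]{BKS}. Base change to $\cO$ gives the form stated above.

\begin{proposition}\label{cong}
Let $\cO$ be generated by a root of unity of $p$-power order, and let $\chi\colon\Gal(K[n]/K)\to\cO^\times$ have $p$-power order. Suppose that $\chi$ is ramified at every prime dividing $n$, and that $\chi(w)\ne1$ for all $w\in\Sigma$. Put $\cL^\flat(\chi)=\sum_\sigma\chi(\sigma)\Phi_M(\sigma x_n)$. Then for $\theta=\phi,\psi$,
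\[
\min\{1,\ord_p\cL^\flat(\chi)\}=\min\{1,\ord_pD^\flat(\theta\chi)\}.
\]
\end{proposition}
\begin{proof}
By symmetry we may take $\theta=\psi$. Put $\xi=\phi^{-1}\chi$. As $\phi$ has order prime to $p$, Theorem~\ref{BH} applies to $\xi$. Also $W\equiv\psi\chi\pmod p$. It therefore suffices to find $\eps\in U_\xi$ with
\begin{equation}\label{goal}
\log_p\eps\equiv-2\cL^\flat(\chi)\pmod p,\qquad \ord_p\log_p\eps=\ord_pD^\flat(W).
\end{equation}

\emph{Step 1: a modular unit.}
View $\phi^{\pm1}$ as Dirichlet characters modulo $M$, equal to zero on nonunits. Write $\phi(d)=\sum_{b\bmod M}\hat\phi(b)\zeta^{bd}$ with $\zeta=e^{2\pi i/M}$. Then $\hat\phi(db)=\phi^{-1}(d)\hat\phi(b)$ for units $d$.

Let $\mathfrak s(A,P)$ be the Siegel function of an elliptic curve and a nonzero torsion point, taken modulo roots of unity \cite[Ch.~2]{KuL}. It is Galois equivariant, and its values at $M$-torsion points of CM curves are units outside $M$. To a point $z$ of the upper half plane attach $A'=\C/(\Z+\Z Mz)$, $P=1/M$ and $Q=z$, and put
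\[
\mathbf u=\sum_{a\in(\Z/M)^\times,\ b\in\Z/M}\mathfrak s(A',aQ+bP)\otimes\phi^{-1}(a)\hat\phi(b).
\]
Replacing $P,Q$ by $d_1P,d_2Q$ multiplies this sum by $\phi(d_1d_2)$ and raises their Weil pairing to the power $d_1d_2$. So $\mathbf u$ depends only on the point $x=(A,C)$ of $Y_0(M^2)$, which determines $A'=A/C[M]$, $\langle P\rangle=C/C[M]$ and $\langle Q\rangle=A[M]/C[M]$. For the same reason $\sigma\mathbf u(x)=\phi(\sigma)\mathbf u(\sigma x)$. Hence
\[
\eps:=\sum_{\sigma\in\Gal(K[n]/K)}\chi(\sigma)\,\mathbf u(\sigma x_n)\in U_\xi .
\]

Up to a power of $q$ depending only on $a$,
\[
\mathfrak s(A',aQ+bP)=\prod_{m>0,\ m\equiv a}(1-\zeta^bq^m)\prod_{m>0,\ m\equiv-a}(1-\zeta^{-b}q^m).
\]
Since $\phi$ vanishes on multiples of $p$, the sum of $\hat\phi$ over each coset of the $p$-primary part of $\Z/M$ is zero. So $\mathbf u$ is a combination of quotients of two such products, with the same $a$ and with $b$ in the same coset. By the $q$-expansion principle, a power of each quotient is congruent to $1$ on $Y$ modulo the maximal ideal of $\Z_p[\zeta]$. Thus $\log_p\mathbf u$ converges in $\mathcal A\otimes\Q_p(\zeta)$. Its $q$-expansion is
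\[
-2\sum_{d,m\geq1}\phi(d)\phi^{-1}(m)\,q^{dm}/d .
\]
For $j$ prime to $M$ we have $a_j\equiv\sum_{dm=j}\phi(d)\psi(m)$ and $\psi(m)\equiv m\phi^{-1}(m)$ modulo $p$. So $\log_p\mathbf u\equiv-2\Phi_M\pmod p$, which gives the first half of \eqref{goal}.

\emph{Step 2: comparison with $\eps_\xi$.}
Write $\doteq$ for equality up to a root of unity. Kronecker's second limit formula says that for a lattice $L$ and a nonzero torsion point $x$ of $\C/L$, the function $\sum_{\alpha\in x+L}|\alpha|^{-2s}$ vanishes at $s=0$ with derivative $-2\log|\mathfrak s(\C/L,x)|$.

Let $\fa$ run over integral ideals prime to $nM$ representing $\operatorname{Pic}(\cO_n)$. One conjugate of $x_n$ has $A'=\C/\cO_n$, with $P$ and $Q$ generating $A'[\fM]$ and $A'[\ol\fM]$. Its image under the Artin symbol of $\fa$ has $A'=\C/\fa^{-1}$, and the natural isogeny raises the Weil pairing of $P,Q$ to the power $\mathrm N\fa$. Hence $2\log|\eps|\doteq Z'(0)$, where
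\[
Z(s)=\sum_\fa\xi(\fa)\sum_{0\ne\alpha\in\fa^{-1}}\phi^{-1}(\alpha\bmod\ol\fM)\,\hat\phi(\alpha\bmod\fM)\,\mathrm N(\alpha\fa)^{-s}.
\]
The function $Z/2$ is Tate's integral of $\xi|\cdot|^s$ over the finite id\`eles, against the function $\phi^{-1}(\alpha\bmod\ol\fM)\hat\phi(\alpha\bmod\fM)$ on $\widehat\cO_n$. The integrand is invariant under $\widehat\cO_n^\times$, which is given volume one. So $Z/2$ is a product of local factors $Z_w$.

Away from $nM$ these are the usual Euler factors, and at $w\mid\ol\fM$ they are $1$. At $\ell\mid n$ the factor is also $1$: the nonunits of $\cO_n\otimes\Z_\ell$ form the set $\ell\cO_K\otimes\Z_\ell$, which contributes zero because $\xi$ is ramified. At $w\in\Sigma$, let $\phi_\ell$ be the component of $\phi$ modulo $\ell^f\,\|\,M$. Then $Z_w(s)\doteq\sum_{i\ge0}\hat\phi_\ell(\ell^i)\xi_w(\ell)^i\ell^{-is}$. If $\phi_\ell$ has conductor $\ell^c>1$, only $i=f-c$ contributes. If it has conductor $1$, then $\hat\phi_\ell(\ell^i)$ is $0$, $-1/\ell$ or $1-1/\ell$ according as $i<f-1$, $i=f-1$ or $i\ge f$. In these two cases, respectively,
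\begin{equation}\label{Zw}
Z_w(0)\doteq\ell^{-c}\sum_{d\bmod\ell^c}\phi_\ell(d)e^{2\pi id/\ell^c},\qquad
Z_w(0)\doteq\frac{1-\ell\xi(w)}{\ell\,(1-\xi(w))}.
\end{equation}
Since $\log|\cdot|$ is injective on $U_\xi$, we conclude that $\eps\doteq\prod_{w\in\Sigma}Z_w(0)\cdot\eps_\xi$.

\emph{Step 3: Euler characteristics.}
Write $h^i_w=\len\rH^i(K_w,W)$, and let $\phi=\omega^j$ on $I_p$ with $1\le j\le p-1$. Let $w\in\Sigma$. If $\phi$ is ramified at $w$, then $h^2_w=0$, and $h^1_w=0$ for $w\neq v$. Otherwise $h^2_w=\ord_p(1-\xi(w))$, and $h^1_w=\ord_p(1-\ell\xi(w))$ for $w\ne v$. The Gauss sum in \eqref{Zw} is a $p$-adic unit for $w\ne v$. For $w=v$ it has valuation $1-j/(p-1)$, by Stickelberger's theorem. In all cases, then,
\begin{equation}\label{ordZ}
\ord_pZ_w(0)=h^1_w-h^2_w\quad(w\ne v),\qquad\ord_pZ_v(0)=-\frac j{p-1}-h^2_v .
\end{equation}

Next, let $F$ be a finite unramified extension of $\Q_p(\mu_p)$ that trivializes $\xi$ at $v$. Let $\Delta=\Gal(F/\Q_p)$, and let $\fm$ be the maximal ideal of $\cO_F$. As $\xi$ is nontrivial on $\Delta$, Kummer theory gives $\rH^1(K_v,W)=((1+\fm)\otimes\xi)^\Delta$. The logarithm identifies $1+\fm^2$ with $\fm^2$, which is cohomologically trivial because $F/\Q_p$ is tame. Also $(1+\fm)/(1+\fm^2)\cong\fm/\fm^2$. So the index of a class in $\rH^1(K_v,W)$ equals the index of its logarithm in $(\fm\otimes\xi)^\Delta$. This last module is generated by $(-p)^{j/(p-1)}$ times a unit of $\cO_F\otimes\cO$. Therefore
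\begin{equation}\label{indv}
\ind\bigl(\eps_\xi,\rH^1(K_v,W)\bigr)=\ord_p\log_p\eps_\xi-\frac j{p-1}.
\end{equation}

If $\log_p\eps_\xi=0$, then $\rH^1(C^\flat(W))$ has positive rank, and both sides of the second half of \eqref{goal} are infinite. Otherwise the long exact sequence of the cone gives
\begin{multline*}
\ord_pD^\flat(W)=\len\rH^2(G_n,W)-\ind\bigl(\eps_\xi,\rH^1(G_n,W)\bigr)\\
+\ind\bigl(\eps_\xi,\rH^1(K_v,W)\bigr)-h^2_v+\sum_{w\in\Sigma\setminus\{v\}}(h^1_w-h^2_w).
\end{multline*}
The first two terms cancel by Theorem~\ref{BH}. By \eqref{ordZ}, \eqref{indv} and Step~2, the others add up to $\ord_p\log_p\eps$.
\end{proof}

Call a family \emph{large} if it has at least two members and $\Psi(w)\neq1$ for all $w\in\Sigma$. A family containing a large family is large.

\begin{corollary}\label{compare}
For a large family, $p\mid D_\phi$ if and only if $p\mid D_\psi$. If $p\nmid D_\phi$, there is a continuous homomorphism $\chi\colon R\to\ol\Z_p$ with $\ord_p\chi(D)=2\ord_p\chi(\cL)<1$.
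\end{corollary}
\begin{proof}
Let $G\in R\setminus pR$. Then $G_1=G\prod_{w\in\Sigma}(\Psi(w)-1)\prod_{\bl\in\bn}(\Psi(\sigma_\bl)-1)$ is also nonzero modulo $p$. A nonzero power series over $\F_p$ has finitely many prime factors. Eliminating one variable at a time, we thus find substitutions $t_\bl=t^{p^{e_\bl}}$ under which $G_1$ stays nonzero in $\F_p[[t]]$. If $\zeta$ has order $p^j$, then $\Z_p[\zeta]/p=\F_p[t]/t^{(p-1)p^{j-1}}$ with $t=\zeta-1$. So for large $j$, the map $\chi\colon1+t_\bl\mapsto\zeta^{p^{e_\bl}}$ satisfies $\ord_p\chi(G_1)<1$. For most $i$ it factors through $\Lambda_i$, and $\chi_i=\chi\circ\Psi_i$ satisfies the hypotheses of Proposition~\ref{cong}.

Taking $G=D_\phi$ or $G=D_\psi$ gives the first assertion. For the second, take $G=D_\phi D_\psi$. By Proposition~\ref{cong} and the congruence in Lemma~\ref{imprimitive}, for most $i$
\[
\ord_pD^\flat(T\otimes\chi_i)=2\ord_p\cL^\flat(\chi_i)<1 .
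\]
By Lemma~\ref{values}, $\cL^\flat(\chi_i)$ is a unit times $\cL(\chi_i)\prod_{w\in\Sigma\setminus\{v\}}P_\ell(\chi_i(w)^{-1})$. These factors cancel against those in Lemma~\ref{imprimitive}. So $\ord_pD(\chi_i)=2\ord_p\cL(\chi_i)<1$, and we pass to the limit.
\end{proof}

\subsection{The choice of a family}

\begin{proposition}\label{exists}
There is a large family with $p\nmid D_\phi$.
\end{proposition}
\begin{proof}
We first construct a large family. For $w\in\Sigma$ write $w^{h_K}=(\varpi_w)$, and let $b_w\colon G_1\to\Z_p(1)$ be a Kummer cocycle of $\varpi_w/\ol\varpi_w$. Its class has infinite order. Since $\rho(G_K)$ contains a scalar acting nontrivially on $\Q_p(1)$, the restriction of $b_w$ to $G_{K(E[p^\infty])}$ is a nonzero homomorphism. Choose $h$ in this group with $b_w(h)\ne0$ for all $w$. As $\tau$ inverts both $\varpi_w/\ol\varpi_w$ and the roots of unity, $b_w((\tau h)^2)=2b_w(h)\neq0$.

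Lemma~\ref{cheb}, applied to the empty family, gives $\bl$ with $b_w(g_\bl^2)\ne0$ for all $w$. So there is $j$ such that, for most $i$, the element $\varpi_w/\ol\varpi_w\equiv\varpi_w^{1-\ell_i}$ is not a $p^j$-th power modulo $\ell_i$. The Artin symbol of $w^{h_K}$ is the class of $\varpi_w$ in $\F_{\ell_i^2}^\times/\F_{\ell_i}^\times$, so $p^j\nmid\eta_{\bl,i}(w)$. Hence $\Psi(w)\ne1$. Adding any second auxiliary prime gives a large family.

Now let $B=R/p$, with fraction field $k$, and choose a large family for which $d=\dim_k\cS_\phi(k)$ is minimal. Suppose $d>0$. Then $p\mid D_\phi$, and so $p\mid D_\psi$ by Corollary~\ref{compare}. Choose nonzero $b_1\in\cS_\phi(B)$ and $b_2\in\cS_\psi(B)$. Their cohomology classes over $k$ are nonzero by Lemma~\ref{matrix}(ii). By Lemma~\ref{span}, each map $h\mapsto b_j((\tau h)^2)$ is a nonzero homomorphism on $\bG_0$, so some $h$ lies outside both kernels. Lemma~\ref{cheb} then gives $\bn'=\bn\cup\{\bl\}$ such that $g=g_\bl$ satisfies
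\[
\phi(g^2)=1,\qquad b_1(g^2)\ne0,\qquad b_2(g^2)\ne0 .
\]

By Lemma~\ref{recip}(ii) for $b_2$ and Proposition~\ref{control}(i), we have $\cS'_\phi(k)=\cS_\phi(k)$. By minimality, $\cS'_\phi(k((t)))$ has dimension at least $d$. So the saturated module $\cS'_\phi(k[[t]])$ surjects onto $\cS_\phi(k)$. Let $c$ lift $b_1$. Since $g^2$ acts trivially on the coefficients, \eqref{commute} gives $((1+t)^{h_K}-1)\,c(g^2)=0$. Thus $c(g^2)=0$, which contradicts $b_1(g^2)\ne0$. Hence $d=0$, that is, $p\nmid D_\phi$.
\end{proof}

\begin{theorem}\label{unit}
For a family as in Proposition~\ref{exists}, $D\cL\neq0$ and $u=\cL^2/D$ is a unit of $R$.
\end{theorem}
\begin{proof}
By Corollary~\ref{compare}, $p\nmid D\cL$. So Theorem~\ref{div} gives $u\in R$. By the same corollary, $u$ maps to a unit under a local homomorphism $\chi$.
\end{proof}

\subsection{Proof of the $p$-converse theorems}\label{final}

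\begin{theorem}\label{overK}
If $\Sel_{p^\infty}(E/K)$ has corank one, then $y_K$ has infinite order.
\end{theorem}
\begin{proof}
Take a family as in Theorem~\ref{unit} and set all its variables equal to $0$. By Proposition~\ref{control}(ii), the kernel of $\bA(0)$ over $\Q_p$ is the space $\cS_T(\Q_p)$ of the empty family. There $e$ spans the Kummer line in $\rH^1(K_v,V)$, which is its own orthogonal complement. By Lemma~\ref{matrix}(ii), this kernel therefore embeds in the Bloch--Kato Selmer group $\rH^1_f(K,V)$, which has dimension one. Hence $\adj\bA(0)\ne0$. Since $u(0)\ne0$, equation \eqref{adj} gives $\bz(0)\ne0$.

Suppose that $y_K$ is torsion. By \eqref{norm} and Proposition~\ref{vectors}(i), the cohomology class of the vector $\bz_i(0)\in\Z_p^{m+1}$ at index $i$ is a multiple of $\kappa(y_K)$. By Lemma~\ref{matrix}(ii), this vector is torsion, hence zero. Then $\bz(0)=\lim\bz_i(0)=0$, a contradiction.
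\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
By Lemma~\ref{noCM} it suffices to prove Theorem~\ref{B}. Let $r\le1$ be the Selmer corank. By the $p$-parity theorem \cite[Thm.~1.4]{DD}, the root number of $E$ is $(-1)^r$. By the main theorem of \cite{BFH}, there is then an imaginary quadratic field $K$, in which all primes dividing $2Np$ split, such that the twist $E^K$ has analytic rank $1-r$. By \cite{GZ,Kol}, the Selmer corank of $E^K$ is $1-r$. So $\Sel_{p^\infty}(E/K)$ has corank one, and $y_K$ has infinite order by Theorem~\ref{overK}.

The Gross--Zagier formula now shows that $L(E,s)L(E^K,s)$ has a simple zero at $s=1$. Therefore $\ord_{s=1}L(E,s)=r$. The assertions about $E(\Q)$ and $\Sha(E/\Q)$ follow from \cite{GZ,Kol}.
\end{proof}

\begin{thebibliography}{CGLS22}

\bibitem[BDP13]{BDP} M.~Bertolini, H.~Darmon, and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013), 1033--1148.

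\bibitem[BFH90]{BFH} D.~Bump, S.~Friedberg, and J.~Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. \textbf{102} (1990), 543--618.

\bibitem[BH23]{BH} D.~Bullach and M.~Hofer, \emph{The equivariant Tamagawa Number Conjecture for abelian extensions of imaginary quadratic fields}, Doc. Math. \textbf{28} (2023); numbering as in arXiv:2102.01545.

\bibitem[BKS16]{BKS} D.~Burns, M.~Kurihara, and T.~Sano, \emph{On zeta elements for $\mathbb G_m$}, Doc. Math. \textbf{21} (2016), 555--626.

\bibitem[Ble06]{Ble} W.~Bley, \emph{Equivariant Tamagawa number conjecture for abelian extensions of a quadratic imaginary field}, Doc. Math. \textbf{11} (2006), 73--118.

\bibitem[BT26]{BT} A.~Burungale and Y.~Tian, \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.

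\bibitem[CGLS22]{CGLS} F.~Castella, G.~Grossi, J.~Lee, and C.~Skinner, \emph{On the anticyclotomic Iwasawa theory of rational elliptic curves at Eisenstein primes}, Invent. Math. \textbf{227} (2022), 517--580.

\bibitem[DD10]{DD} T.~Dokchitser and V.~Dokchitser, \emph{On the Birch--Swinnerton-Dyer quotients modulo squares}, Ann. of Math. \textbf{172} (2010), 567--596.

\bibitem[DI95]{DI} F.~Diamond and J.~Im, \emph{Modular forms and modular curves}, Seminar on Fermat's Last Theorem, CMS Conf. Proc. \textbf{17} (1995), 39--133.

\bibitem[Gro84]{Gr84} B.~Gross, \emph{Heegner points on $X_0(N)$}, Modular forms (Durham, 1983), Horwood, 1984, 87--105.

\bibitem[Gro91]{Gr91} B.~Gross, \emph{Kolyvagin's work on modular elliptic curves}, $L$-functions and arithmetic, LMS Lecture Note Ser. \textbf{153} (1991), 235--256.

\bibitem[GV00]{GV} R.~Greenberg and V.~Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. \textbf{142} (2000), 17--63.

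\bibitem[GZ86]{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem[How04]{How} B.~Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. \textbf{140} (2004), 1439--1472.

\bibitem[JLZ21]{JLZ} D.~Jetchev, D.~Loeffler, and S.~L. Zerbes, \emph{Heegner points in Coleman families}, Proc. Lond. Math. Soc. \textbf{122} (2021), 124--152.

\bibitem[KL81]{KuL} D.~Kubert and S.~Lang, \emph{Modular units}, Grundlehren Math. Wiss. \textbf{244}, Springer, 1981.

\bibitem[KL19]{KrL} D.~Kriz and C.~Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma \textbf{7} (2019), e15.

\bibitem[Kol90]{Kol} V.~Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Progr. Math. \textbf{87} (1990), 435--483.

\bibitem[Kri16]{Kri} D.~Kriz, \emph{Generalized Heegner cycles at Eisenstein primes and the Katz $p$-adic $L$-function}, Algebra Number Theory \textbf{10} (2016), 309--374.

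\bibitem[KY24a]{KYa} T.~Keller and M.~Yin, \emph{On the anticyclotomic Iwasawa theory of newforms at Eisenstein primes of semistable reduction}, arXiv:2402.12781.

\bibitem[KY24b]{KY} T.~Keller and M.~Yin, \emph{$p$-converse theorems for elliptic curves of potentially good ordinary reduction at Eisenstein primes}, arXiv:2410.23241.

\bibitem[Maz79]{Maz} B.~Mazur, \emph{On the arithmetic of special values of $L$ functions}, Invent. Math. \textbf{55} (1979), 207--240.

\bibitem[Nek06]{Nek} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[Ope26a]{OA1} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Ope26b]{OA2} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem[Rub91]{Rub} K.~Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. \textbf{103} (1991), 25--68.

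\bibitem[Ser68]{Se68} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Ser72]{Se72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem[Sta80]{Sta} H.~Stark, \emph{$L$-functions at $s=1$. IV. First derivatives at $s=0$}, Adv. Math. \textbf{35} (1980), 197--235.

\bibitem[Swe20]{Swe} N.~Sweeting, \emph{Kolyvagin's Conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\end{thebibliography}
\end{document}
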